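\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathbb E}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\Ai}{\operatorname{Ai}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\de}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\sg}{\sigma}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\mt}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}

\begin{document}

\title[Yang--Mills theory on the sphere]
{The Gross--Taylor expansion of Yang--Mills theory on the sphere. Strong coupling phase}
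\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We find the complete large $N$ expansion of the partition function $Z_N$ of two-dimensional Yang--Mills theory on the sphere, with gauge group $U(N)$ or $SU(N)$, for every area $A>\pi^2$. We prove the conjecture of Gross and Taylor that $\log Z_N\sim\sum_gN^{2-2g}F_g(A)$, where $F_g$ is the genus $g$ term of their sum over branched coverings. The series for $F_g$ converge beyond a value of $A$ which does not depend on $g$, and their sums continue analytically to the whole strong coupling phase. The proof combines the Riemann--Hilbert analysis of discrete orthogonal polynomials having a saturated region with an iteration of the Nekrasov equation for pairs of Young diagrams.
\end{abstract}

\maketitle

\section{Introduction and formulation of the main result}

\subsection{Definition of the model}
The partition function of Yang--Mills theory on a closed surface is a sum over the irreducible representations of the gauge group, see Migdal \cite{Mig} and Witten \cite{Wit}. The representations of $U(N)$ are labeled by signatures $\La=(\La_1\ge\dots\ge\La_N)\in\Z^N$. Their dimensions and Casimir numbers are
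\begin{equation}\label{weyl}
\dim\La=\prod_{i<j}\frac{\La_i-\La_j+j-i}{j-i}\,,\qquad
c_2(\La)=\sum_{i=1}^N\La_i(\La_i+N+1-2i).
\end{equation}
For $A>0$ and $\tau\in\R$ put
\begin{equation}\label{Ztau}
Z_N(A,\tau)=\sum_\La(\dim\La)^2e^{-\frac A{2N}c_2(\La+\tau)},
\end{equation}
where $\La+\tau$ is obtained by adding $\tau$ to all entries of $\La$. On the sphere of area $A$, the partition functions for $U(N)$ and $SU(N)$ are
\[
Z_N^{U}(A)=Z_N(A,0),\qquad
Z_N^{SU}(A)=\sum_{\La:\,\La_N=0}(\dim\La)^2e^{-\frac A{2N}\left(c_2(\La)-|\La|^2/N\right)},
\]
with $|\La|=\sum\La_i$. Since $c_2(\La+s)=c_2(\La)+2s|\La|+Ns^2$, a Gaussian integration gives
\begin{equation}\label{SU}
Z_N^{SU}(A)=\sqrt{\frac A{2\pi}}\int_{-1/2}^{1/2}Z_N(A,\tau)\,d\tau .
\end{equation}

\subsection{Exact solution for a finite $N$}
The numbers $x_i=\frac1N\left(\La_i+\tau+\frac{N+1}2-i\right)$ are distinct points of the lattice
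\[
\cL=\tfrac1N\left(\Z+\tau+\tfrac{N-1}2\right),
\]
and $c_2(\La+\tau)=N^2\sum x_i^2-N(N^2-1)/12$. Let $P_j$ be the monic polynomials orthogonal on $\cL$ with a Gaussian weight,
\[
\sum_{x\in\cL}P_i(x)P_j(x)w(x)=h_j\de_{ij},\qquad w(x)=e^{-NAx^2/2}.
\]
By \eqref{weyl}, the terms of \eqref{Ztau} are proportional to $\prod_{i<j}(x_i-x_j)^2\prod_iw(x_i)$. Thus $Z_N$ is a Hankel determinant of a discrete measure, and
\begin{equation}\label{hankel}
Z_N(A,\tau)=e^{A(N^2-1)/24}N^{N(N-1)}\prod_{j=0}^{N-1}\frac{h_j}{(j!)^2}\,.
\end{equation}
After normalization, these terms define a discrete orthogonal polynomial ensemble of $N$ particles on $\cL$.

\subsection{The string series}
For a Young diagram $\la$, let $|\la|$ be the number of its boxes and $H(\la)$ the product of its hook lengths. Let $c(\square)=j-i$ be the content of the box in row $i$ and column $j$, and let $\kappa(\la)=\sum_{\square\in\la}c(\square)$. If two diagrams $\la,\mu$ have at most $N$ rows together, then the signature $[\la,\mu]=(\la_1,\la_2,\dots,0,\dots,-\mu_2,-\mu_1)$ has the dimension
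\begin{equation}\label{dim}
D_N(\la,\mu)=\frac{\prod_{\square\in\la}(N+c)\prod_{\square'\in\mu}(N+c')}{H(\la)H(\mu)}
\prod_{\square\in\la}\prod_{\square'\in\mu}\left(1-\frac1{(N+c+c')^2}\right),
\end{equation}
where $c=c(\square)$ and $c'=c(\square')$, see Appendix \ref{appA}. Also,
\begin{equation}\label{cas}
c_2([\la,\mu]+s)=N(|\la|+|\mu|)+2\kappa(\la)+2\kappa(\mu)+2s(|\la|-|\mu|)+Ns^2 .
\end{equation}
Gross and Taylor \cite{GT1}, \cite{GT2} replace the sum over signatures by a sum over \emph{all} pairs of diagrams, and they expand each term in $1/N$. To state their formula, set
\begin{equation}\label{W}
W(\la,\mu)=D_N(\la,\mu)^2q_1^{|\la|}q_2^{|\mu|}e^{-\frac AN(\kappa(\la)+\kappa(\mu))},
\qquad \cZ(q_1,q_2)=\sum_{\la,\mu}W(\la,\mu).
\end{equation}
The \emph{string series} is
\begin{equation}\label{GT}
Z^{\rm str}=\int\cZ\big(qe^{-As/N},qe^{As/N}\big)\,\nu(ds),
\end{equation}
where
\[
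\nu=\sum_{n\in\Z}q^{n^2}\de_n\quad\text{for }U(N),\qquad
\nu(ds)=\sqrt{\frac A{2\pi}}\,e^{-As^2/2}ds\quad\text{for }SU(N).
\]
For $SU(N)$ the integration multiplies each term by $e^{A(|\la|-|\mu|)^2/2N^2}$. We regard \eqref{GT} as a formal power series in $q$ whose coefficients are Laurent series in $1/N$. The physical value of $q$ is $e^{-A/2}$.

It is shown in \cite{GT1}, \cite{GT2} that this series counts branched coverings of the sphere, with $|\la|$ sheets of one orientation and $|\mu|$ sheets of the other, joined by tubes. A covering of Euler characteristic $\chi$ carries the factor $N^\chi$; see also Cordes, Moore and Ramgoolam \cite{CMR}. Accordingly,
\begin{equation}\label{genus}
\log Z^{\rm str}=\sum_{g=0}^\infty N^{2-2g}\cF_g(q,A),
\end{equation}
where $\cF_g$ is a formal series in $q$ with coefficients polynomial in $A$. For instance,
\[
\cF_0=2q+\left(\tfrac12A^2-2A-1\right)q^2+\cdots .
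\]
We will not use the geometric interpretation, and the form of \eqref{genus} is reproved below.

\subsection{Main result: Asymptotics of the partition function}
The conjecture of Gross and Taylor is that \eqref{genus} is the large $N$ expansion of $\log Z_N$. On surfaces of positive genus the partition function stays bounded, and the sum is dominated by diagrams of bounded size. Its limit was found rigorously by Lemoine \cite{Lem}, and on the torus the conjecture was proved by Lemoine and Ma\"\i da \cite{LeM}. The formal series for one orientation was studied by Novak \cite{Nov}.

On the sphere the typical diagrams have of the order of $N^2$ boxes, so a termwise expansion in $1/N$ cannot be justified directly. Douglas and Kazakov \cite{DK} computed $\lim N^{-2}\log Z_N$ and discovered a third order phase transition at $A=\pi^2$. For $A>\pi^2$ they expressed the limit in elliptic integrals, and they observed that the first terms of its expansion at large $A$ agree with $\cF_0$. Rigorous treatments of the limit were given by Boutet de Monvel and Shcherbina \cite{BS} and by L\'evy and Ma\"\i da \cite{LM}, and the limit of Wilson loops was obtained by Dahlqvist and Norris \cite{DN}. Liechty and Wang \cite{LW} found the asymptotics of $P_N$ and $h_N$ on both sides of the transition. Fluctuations and expansions for general discrete ensembles are studied in \cite{BGG1}, \cite{BGG2}. To our knowledge, the identification of the coefficients with the string series has remained open on the sphere.

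We prove the conjecture in the whole strong coupling phase.

\begin{theo}\label{main}
Let the gauge group be $U(N)$ or $SU(N)$, and let $Z_N(A)$ be the corresponding partition function.
\begin{enumerate}
\item There is $A_0$ such that for all $g\ge0$ and $A\ge A_0$, the series $\cF_g(q,A)$ converges absolutely at $q=e^{-A/2}$. Its sum $F_g(A)$ extends to a real analytic function on $(\pi^2,\infty)$.
\item For every $J\ge0$, as $N\to\infty$,
\begin{equation}\label{mainf}
\log Z_N(A)=\sum_{g=0}^JN^{2-2g}F_g(A)+O(N^{-2J}),
\end{equation}
uniformly on compact subsets of $(\pi^2,\infty)$.
\item For both groups, $F_0'(A)=\frac1{24}-\frac12\int x^2\rho(x)dx$, where $\rho$ is the Douglas--Kazakov density \eqref{rho}.
\end{enumerate}
\end{theo}

The interval $(\pi^2,\infty)$ cannot be enlarged, since the limit of $N^{-2}\log Z_N$ is not analytic at $\pi^2$. We do not determine the least possible $A_0$; the range of convergence was examined numerically by Taylor \cite{Tay}.

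Our starting point is the method by which Bleher and Liechty \cite{BL} solved the six-vertex model in the antiferroelectric phase. There too the partition function is a product of norms of polynomials orthogonal on an infinite lattice, and the equilibrium measure has two bands separated by a saturated region. In Sections \ref{secEM}--\ref{secX} we carry this analysis, which for the Gaussian weight goes back to \cite{LW}, to all orders. As in the work of Ercolani and McLaughlin \cite{EM} on continuous weights, it gives an expansion with analytic coefficients, but it does not identify them. In Sections \ref{secY}--\ref{secZ} we identify them for large $A$, where the saturated region splits a configuration into two small Young diagrams and an integer.

\section{Equilibrium measure}\label{secEM}

\subsection{The end-points and the density}
Let $K,E$ be the complete elliptic integrals of modulus $k$, and $K',E'$ those of modulus $k'=\sqrt{1-k^2}$. Following \cite{DK}, for $A>\pi^2$ define $k\in(0,1)$ and $\al,\be,m$ by
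\begin{equation}\label{ends}
A=8EK-4k'^2K^2,\qquad \be=\frac{4K}A,\qquad \al=k\be,\qquad m=\be^2\left(1-\frac EK\right).
\end{equation}
We call $\al<|x|<\be$ the \emph{bands}, $|x|<\al$ the \emph{saturated region}, and $|x|>\be$ the \emph{voids}. Let $R(z)=(z^2-\al^2)(z^2-\be^2)$, and take $\sqrt{R(z)}\sim z^2$ at infinity, with cuts on the bands. Put
\begin{equation}\label{rho}
\rho(x)=\begin{cases}1,&|x|\le\al,\\[1mm]
\displaystyle\frac A{2\pi}\int_{|x|}^\be\frac{(s^2-m)\,ds}{\sqrt{|R(s)|}},&\al\le|x|\le\be,\\[3mm]
0,&|x|\ge\be.\end{cases}
\end{equation}

\subsection{$g$-function}
On $\C\setminus(-\infty,\be]$ define
\[
g(z)=\int\log(z-x)\rho(x)dx,\qquad \varphi(z)=g(z)-\frac{Az^2}4-\frac l2,
\]
where the constant $l$ is fixed by $\varphi(\be)=0$. Boundary values from above and below are marked by $\pm$.

\begin{prop}\label{propEM}
The numbers $k,\al,\be,m$ are real analytic in $A>\pi^2$, $0<m<\al^2$, and $\rho$ is a continuous probability density. Moreover:
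\begin{enumerate}
\item $\varphi''(z)=-\frac A2(z^2-m)/\sqrt{R(z)}$ and $\varphi'(\be)=0$.
\item $\Im\varphi_\pm(x)=\pm\pi\int_x^\infty\rho(s)ds$. The function $\Re\varphi(x)$ is positive in the saturated region, zero on the bands, and negative in the voids.
\item There is $\ep>0$, locally uniform in $A$, such that for $0<|y|\le\ep$,
\begin{equation}\label{signs}
\Re\varphi(x+iy)>0\ \ \text{if }|x|\le\be,\qquad
\Re\varphi(x+iy)<\pi|y|\ \ \text{if }|x|\ge\al .
\end{equation}
\end{enumerate}
\end{prop}

This proposition is proved in the next section.

\section{Proof of Proposition \ref{propEM}}

The right side of the first equation in \eqref{ends} runs from $\pi^2$ to $\infty$ as $k$ runs from $0$ to $1$. Its derivative is $8E(E-k'^2K)/(kk'^2)>0$, so $k(A)$ is analytic. The integrals of $1/\sqrt{|R|}$ and $s^2/\sqrt{|R|}$ are equal to $K/\be$ and $\be(K-E)$ over $(0,\al)$, and to $K'/\be$ and $\be E'$ over $(\al,\be)$. Together with Legendre's relation, this turns \eqref{ends} into
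\begin{equation}\label{three}
\int_0^\al\frac{s^2-m}{\sqrt{|R|}}ds=0,\qquad
\frac A{2\pi}\int_\al^\be\frac{s^2-m}{\sqrt{|R|}}ds=1,\qquad
\frac A2\left(\frac{\al^2+\be^2}2-m\right)=1 .
\end{equation}
By the first equation, $0<m<\al^2$. By the second, $\rho$ is continuous. It decreases on $[\al,\be]$, and $1-\rho(\al+s)\ge c\sqrt s$ for $0\le s\le1$, with some $c>0$.

Let $h(z)=-\frac A2\int_\be^z(s^2-m)\,ds/\sqrt{R(s)}$. The integrand is even, so $h$ is single-valued in $\C\setminus[-\be,\be]$. The values of $\sqrt R_+$ on $(\al,\be)$, $(-\al,\al)$, $(-\be,-\al)$ are $i\sqrt{|R|}$, $-\sqrt{|R|}$, $-i\sqrt{|R|}$. Hence \eqref{three} gives $h_\pm=\mp\pi i\rho$ on the bands, and
\begin{equation}\label{hgap}
h_\pm(x)=\mp\pi i-\frac A2\int_x^\al\frac{s^2-m}{\sqrt{|R|}}ds,\qquad|x|<\al .
\end{equation}
In particular $h(-\be)=h(\be)=0$, so $h$ is odd. By the third equation in \eqref{three}, $h(z)=-Az/2+1/z+O(z^{-3})$. Therefore $h(z)+Az/2$ is the Cauchy transform of $\rho$. It follows that $\int\rho=1$ and $h=\varphi'$, which is (1).

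The formula for $\Im\varphi_\pm$ follows from the definition of $g$. The function $\Re\varphi(x)$ is even and vanishes on the bands. On $(0,\al)$ its derivative is negative by \eqref{hgap} and \eqref{three}. On $(\be,\infty)$ we have $\varphi''<0$. This proves (2).

Let $\Pi_s$ be the Poisson kernel. Then
\[
\Re\varphi(x+iy)=\Re\varphi(x)+\pi\int_0^{|y|}(\Pi_s*\rho)(x)\,ds+\frac{Ay^2}4,
\]
which gives the first inequality in \eqref{signs}. For $x\ge\al$ and $s\le1$, the interval $[x+s,x+2s]$ contributes at least $c'\sqrt s$ to $\Pi_s*(1-\rho)(x)$. Hence $\Re\varphi(x+iy)-\pi|y|\le-c''|y|^{3/2}+Ay^2/4$ for $|x|\ge\al$, and the second inequality follows. \qed

\section{Riemann--Hilbert approach: Interpolation problem}

Let $Cf(z)=\sum_{x\in\cL}f(x)/(z-x)$ and
\[
\mathbf P(z)=\mt{P_N(z)}{-\frac1{2\pi iN}C(wP_N)(z)}{-\frac{2\pi iN}{h_{N-1}}P_{N-1}(z)}{\frac1{h_{N-1}}C(wP_{N-1})(z)} .
\]
Up to a constant conjugation, this is the solution of the Interpolation Problem (IP) of \cite{BoB}, \cite{BKMM}. Denote its columns by $f$ and $u$. The column $f$ is entire, and $u$ has simple poles with
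\begin{equation}\label{res}
\operatorname*{Res}_{z=x}u(z)=-\frac{w(x)f(x)}{2\pi iN},\qquad x\in\cL .
\end{equation}
By orthogonality, as $z\to\infty$ at a distance at least $1/4N$ from $\cL$,
\begin{equation}\label{Pinf}
\mathbf P(z)z^{-N\sg_3}\sim I+\frac{\mathbf P_1}z+\frac{\mathbf P_2}{z^2}+\cdots,\qquad
[\mathbf P_1]_{12}[\mathbf P_1]_{21}=\frac{h_N}{h_{N-1}} .
\end{equation}
Here and below $\sg_1,\sg_3$ are the Pauli matrices.

In any orthogonal polynomial ensemble, $\E\prod(z-x_i)=P_N(z)$ and $\operatorname{Var}\sum x_i=h_N/h_{N-1}$. If $P_N=z^N+p_1z^{N-1}+p_2z^{N-2}+\cdots$, it follows that $\E\sum x_i^2=p_1^2+h_N/h_{N-1}-2p_2$. Differentiation of \eqref{Ztau} then gives
\begin{equation}\label{diffid}
\partial_A\log Z_N(A,\tau)=\frac{N^2-1}{24}-\frac N2\left(p_1^2+\frac{h_N}{h_{N-1}}-2p_2\right).
\end{equation}

\section{Reduction of IP to RHP}

The function $\chi(z)=\exp\left[2\pi i\left(Nz-\tau-\frac{N-1}2\right)\right]$ equals $1$ on $\cL$. Define three columns,
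\[
v_0=w^{1/2}f,\qquad v_+=w^{-1/2}u+\frac{\chi}{\chi-1}v_0,\qquad v_-=w^{-1/2}u+\frac1{\chi-1}v_0 .
\]
By \eqref{res} they are entire, and $v_0=v_+-v_-$. Put $\Psi=(v_0,w^{-1/2}u)$ for $|\Im z|>\ep$. For $|\Im z|<\ep$ define $\Psi$ by the following table, according to the position of $\Re z$:
\begin{equation}\label{table}
\begin{array}{c|ccc}
&\text{void}&\text{band}&\text{saturated}\\ \hline
\Im z>0&(v_0,\,v_+)&(-v_-,\,v_+)&(-v_-,\,v_+-\chi v_-)\\
\Im z<0&(v_0,\,v_-)&(v_+,\,v_-)&(v_+,\,v_--\chi^{-1}v_+)
\end{array}
\end{equation}
This combines the removal of the poles and the opening of lenses of \cite[Sections 5--7]{BL} in one step. Let
\[
\mathbf S(z)=e^{-Nl\sg_3/2}\,\Psi(z)\,e^{-N\varphi(z)\sg_3}.
\]
The matrix $\mathbf S$ is analytic off the contour $\Sigma$ formed by the lines $\Im z=0,\pm\ep$ and by the four vertical segments joining them through $\pm\al,\pm\be$. By \eqref{Pinf}, $\mathbf S(z)\sim I+\mathbf S_1/z+\mathbf S_2/z^2+\cdots$ at infinity. Inside the strips this holds because $w$ has Gaussian decay, and near the points of $\cL$ by the maximum principle.

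Outside the strips, $\mathbf P=e^{Nl\sg_3/2}\mathbf Se^{N(g-l/2)\sg_3}$. Also $e^{Ng}=z^N(1-Nm_2/2z^2+\cdots)$, where $m_2=\int x^2\rho\,dx$. Thus \eqref{diffid} becomes
\begin{equation}\label{diffS}
\partial_A\log Z_N(A,\tau)=\frac{N^2-1}{24}-\frac{N^2m_2}2-\frac N2\left[\mathbf S_1^2-2\mathbf S_2\right]_{11}.
\end{equation}

\begin{prop}\label{jumps}
On the bands, $\mathbf S_+=\mathbf S_-\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. Outside fixed neighborhoods of $\pm\al,\pm\be$, the jump matrix of $\mathbf S$ is $e^{2\pi i\tau\sg_3}+O(e^{-cN})$ in the saturated region, and it is $I+O(e^{-cN(1+|z|^2)})$ on the remaining parts of $\Sigma$, with some $c>0$.
\end{prop}

\begin{proof}
We list each triple of matrices in the order void, band, saturated. By \eqref{table}, on the real line $\Psi_-^{-1}\Psi_+$ is
\[
\mt1101,\qquad\mt01{-1}0,\qquad\mt{-\chi^{-1}}0{-1}{-\chi}.
\]
If $j$ denotes this matrix, the jump of $\mathbf S$ is $e^{N\varphi_-\sg_3}je^{-N\varphi_+\sg_3}$. In the saturated region $\varphi_+-\varphi_-=2\pi i(\frac12-x)$, so $-\chi^{-1}e^{-N(\varphi_+-\varphi_-)}=e^{2\pi i\tau}$. The claims on the real line now follow from Proposition \ref{propEM}(2).

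On crossing the line $\Im z=\ep$ upward, $\Psi$ is multiplied on the right by
\[
\mt1{\frac\chi{1-\chi}}01,\qquad\mt1{\frac\chi{1-\chi}}1{\frac1{1-\chi}},\qquad\mt{1-\chi}01{\frac1{1-\chi}}.
\]
On crossing $\Im z=-\ep$ downward we get the same matrices, with $\chi^{-1}$ in place of $\chi$ and with the opposite signs off the diagonal. On the vertical segments the jumps are unipotent. They are lower triangular with the entry $\pm1$ for $|\Re z|=\be$, and upper triangular with the entry $\pm\chi^{\operatorname{sgn}\Im z}$ for $|\Re z|=\al$.

The passage to $\mathbf S$ multiplies the entry $12$ by $e^{2N\varphi}$ and the entry $21$ by $e^{-2N\varphi}$. Since $|\chi^{\operatorname{sgn}\Im z}|=e^{-2\pi N|\Im z|}$, all of these entries are exponentially small by \eqref{signs}. The decay at infinity comes from the term $-Az^2/4$ in $\varphi$.
\end{proof}

\section{Model RHP}

We need a matrix $\mathbf M$, analytic off $[-\be,\be]$, with $\mathbf M(\infty)=I$, with the jump $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ on the bands, and with the jump $e^{2\pi i\tau\sg_3}$ in the saturated region. This problem is solved in \cite{DKMVZ1} and \cite[Section 8]{BL}. Put
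\[
\gamma=\left(\frac{(z+\be)(z-\al)}{(z+\al)(z-\be)}\right)^{1/4},\qquad
\omega_\pm=\frac\pi A\int_\be^z\frac{ds}{\sqrt{R(s)}}\pm\frac\pi4,
\]
and let $\vartheta$ be the Jacobi function $\vartheta_3$ with nome $e^{-\pi K'/2K}$. The solution is
\begin{equation}\label{M}
\mathbf M=\frac{\vartheta(0)}{\vartheta(\pi\tau)}
\mt{\frac{\gamma+\gamma^{-1}}2\frac{\vartheta(\omega_--\pi\tau)}{\vartheta(\omega_-)}}
{\frac{\gamma-\gamma^{-1}}{-2i}\frac{\vartheta(\omega_++\pi\tau)}{\vartheta(\omega_+)}}
{\frac{\gamma-\gamma^{-1}}{2i}\frac{\vartheta(\omega_+-\pi\tau)}{\vartheta(\omega_+)}}
{\frac{\gamma+\gamma^{-1}}2\frac{\vartheta(\omega_-+\pi\tau)}{\vartheta(\omega_-)}} .
\end{equation}
The only zero of the denominators on this sheet is at $z=0$, and it is canceled by $\gamma-\gamma^{-1}$. We have $\det\mathbf M=1$, and $\mathbf M$ has at most inverse fourth root singularities at the end-points. Since $\vartheta(\pi\tau)>0$, it is real analytic in $(A,\tau)$.

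\section{Parametrices at the turning points}\label{secP}

Let $\varpi=e^{2\pi i/3}$ and
\[
y_0(s)=\sqrt{2\pi}\,\Ai(s),\qquad y_+(s)=-\varpi^2y_0(\varpi^2s),\qquad y_-(s)=\varpi y_0(\varpi s).
\]
The columns $a_*=(y_*,y_*')^T$ satisfy $a_0=a_+-a_-$. In the quadrants I, II, III, IV define $\mathbf A(s)$ as
\begin{equation}\label{pattern}
(a_0,a_+),\qquad(-a_-,a_+),\qquad(a_+,a_-),\qquad(a_0,a_-),
\end{equation}
respectively. With $\xi=\frac23s^{3/2}$, the asymptotic series of the Airy function gives
\begin{equation}\label{Airy}
\mathbf A(s)e^{\xi\sg_3}\sim s^{-\sg_3/4}\mathbf B\Big(I+\sum_{j\ge1}\mathbf c_j\xi^{-j}\Big),\qquad
\mathbf B=\frac1{\sqrt2}\mt1i{-1}i ,
\end{equation}
where the matrices $\mathbf c_j$ are constant. Each of the four expressions in \eqref{pattern} has this expansion in a slightly wider sector. We may therefore replace the imaginary axis by the image of a vertical segment of $\Sigma$.

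\subsection{Outer turning point}
Near $\be$, put $\xi=-N\varphi(z)$ and $\Theta=I$. By Proposition \ref{propEM}(1), $N^{-2/3}s$ is a conformal coordinate at $\be$, and it does not depend on $N$. By \eqref{table}, $\Psi$ has the form \eqref{pattern} with $v_*$ in place of $a_*$. Hence $\mathbf S\Theta$ has the same jumps as $\mathbf A(s)e^{\xi\sg_3}$.

\subsection{Inner turning point}
Near $\al$, for $\pm\Im z>0$, put
\[
\xi=N\left[\varphi(z)\mp\pi i\left(\tfrac12-z\right)\right],\qquad\Theta=e^{\mp\pi i\tau\sg_3}\sg_1 .
\]
Then $\xi=cN(\al-z)^{3/2}(1+O(z-\al))$ with $c>0$. So $N^{-2/3}s$ is again a conformal coordinate, which now exchanges the two half-planes. Let
\[
\tilde v_\pm=\chi^{\mp1/2}v_\pm,\qquad\tilde v_0=\tilde v_+-\tilde v_-,\qquad
\chi^{1/2}=e^{\pi i(Nz-\tau-(N-1)/2)} .
\]
Substitution into \eqref{table} gives $\mathbf S\Theta=ie^{-Nl\sg_3/2}\,\tilde\Psi\,e^{\xi\sg_3}$. Here, as a function of $s$, the matrix $\tilde\Psi$ has the form \eqref{pattern} with $\tilde v_*$ in place of $a_*$. Hence $\mathbf S\Theta$ once more has the same jumps as $\mathbf A(s)e^{\xi\sg_3}$.

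\subsection{Matching}
In both cases $\mathbf M\Theta$ has the same jump as $s^{-\sg_3/4}\mathbf B$. Thus $\mathbf E=\mathbf M\Theta\mathbf B^{-1}s^{\sg_3/4}$ has no jump. Its singularity at the turning point is at most an inverse square root, so it is removable. In a small fixed disk around the turning point define
\[
\mathbf U=\mathbf E\,\mathbf A(s)e^{\xi\sg_3}\Theta^{-1}.
\]
Then $\mathbf S\mathbf U^{-1}$ is analytic in the disk. On its boundary, by \eqref{Airy},
\begin{equation}\label{match}
\mathbf U\mathbf M^{-1}\sim I+\sum_{j\ge1}N^{-j}\mathbf L_j(z),\qquad
\mathbf L_j=(N/\xi)^{j}\,\mathbf M\Theta\,\mathbf c_j\,\Theta^{-1}\mathbf M^{-1}.
\end{equation}
The matrices $\mathbf L_j$ do not depend on $N$. They are meromorphic in the disk, with a pole only at the turning point, and they are real analytic in $(A,\tau)$. The parametrices at $-\al$ and $-\be$ are obtained from the symmetry $\mathbf S(z;\tau)=\sg_3\mathbf S(-z;-\tau)\sg_3$, which $\mathbf M$ also has.

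\section{The final transformation of the RHP}\label{secX}

\begin{prop}\label{propRH}
There are real analytic functions $a_j(A,\tau)$ on $(\pi^2,\infty)\times\R$ such that for every $J$, uniformly on compact sets,
\begin{equation}\label{expA}
\partial_A\log Z_N(A,\tau)=\sum_{j=0}^{J-1}N^{2-j}a_j(A,\tau)+O(N^{2-J}).
\end{equation}
The first of them is $a_0=\frac1{24}-\frac{m_2}2$.
\end{prop}

\begin{proof}
Let $\mathbf X=\mathbf S\mathbf U^{-1}$ in the four disks and $\mathbf X=\mathbf S\mathbf M^{-1}$ elsewhere. On the circles, oriented clockwise, its jump $j_X$ has the expansion \eqref{match}. On the rest of its contour, $j_X=I+O(e^{-cN(1+|z|^2)})$ by Proposition \ref{jumps}. We have
\[
\mathbf X(z)=I+\frac1{2\pi i}\int\frac{\mathbf X_-(s)(j_X(s)-I)}{s-z}\,ds .
\]
Taking boundary values gives an equation for $\mathbf X_--I$ in $L^2$, with an operator of norm $O(1/N)$. We solve it by a Neumann series and insert \eqref{match}, as in \cite[Section 7]{DKMVZ2}.

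It follows that the coefficients of $z^{-1}$ and $z^{-2}$ in $\mathbf X$ at infinity have complete expansions in $1/N$. Each term of these expansions is a finite sum of iterated contour integrals of the $\mathbf L_j$ over the circles. The circles can be kept fixed under a small change of $A$, so each term is real analytic in $(A,\tau)$. Since $\mathbf S=\mathbf X\mathbf M$ near infinity, the same is true for $\mathbf S_1$ and $\mathbf S_2$. It remains to use \eqref{diffS}.
\end{proof}

\section{Reduction to a pair of Young diagrams}\label{secY}

From now on
\[
\de=10^{-3},\qquad L=\lfloor\de N\rfloor,\qquad\eta=\max(|q_1|,|q_2|)\,e^{A/4}.
\]
Let $\cZ_L(q_1,q_2)$ be the sum \eqref{W} restricted to diagrams $\la,\mu$ with at most $L$ rows and $L$ columns each.

\begin{lem}\label{confine}
For sufficiently large $A$ and $q=e^{-A/2}$, uniformly in $|\tau|\le\frac12$,
\begin{equation}\label{conf}
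Z_N(A,\tau)=\left(1+O(e^{-N})\right)\sum_{s\in\tau+\Z,\ |s|\le L}e^{-As^2/2}\cZ_L\big(qe^{-As/N},qe^{As/N}\big).
\end{equation}
\end{lem}

\begin{proof}
The probability that $x\in\cL$ is occupied is the maximum of
\[
w(x)p(x)^2\Big/\sum_{y\in\cL}w(y)p(y)^2
\]
over nonzero polynomials $p$ of degree less than $N$. Consider the nodes $z_i=\frac1N(\tau+\frac{N+1}2-i)$, $1\le i\le N$, and their Lagrange polynomials $\ell_i$. We have $|z_i|\le\frac12$. Any other point $y\in\cL$ has $|y|\ge\frac12$, and
\[
|\ell_i(y)|\le\frac{\left(N(2|y|+1)\right)^{N-1}}{(N-1)!}\le e^{N(1+2|y|)}\le e^{8Ny^2}.
\]
Put $\theta(i,y)=\ell_i(y)^2w(y)/w(z_i)$. By the interpolation formula and the Cauchy--Schwarz inequality, $y$ is occupied with probability at most $\sum_i\theta(i,y)$. By taking $p=\ell_i$, we see that $z_i$ is vacant with probability at most $\sum_y\theta(i,y)$, where the sum omits the nodes.

Let $\de_1=\de/3$. If $|y|\ge\frac12+\de_1$ or $|z_i|\le\frac12-\de_1$, then $y^2-z_i^2\ge\de_1y^2$, and so
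\[
\theta(i,y)\le e^{-N(A\de_1/2-16)y^2}.
\]
Suppose that $A\de_1\ge48$. Then with probability $1-O(e^{-N})$, all sites with $|x|\le\frac12-\de_1$ are occupied and all sites with $|x|\ge\frac12+\de_1$ are vacant.

On this event $|\La_i+\tau|\le\de_1N+1$ for all $i$. Also, $\La_i$ is constant on an interval of indices which omits at most $2\de_1N+1$ of them. Hence for large $N$ we have $\La+\tau=[\la,\mu]+s$, where $|s|\le L$ and $\la,\mu$ have at most $L$ rows and columns. Different triples $(s,\la,\mu)$ of this kind give different signatures, because $s$ is the middle entry. By \eqref{cas}, their total weight is the sum in \eqref{conf}.
\end{proof}

\begin{prop}\label{propZ}
As a formal series in $q_1,q_2$,
\begin{equation}\label{formal}
\log\cZ=\sum_{g\ge0}N^{2-2g}\Phi_g(q_1,q_2),
\end{equation}
where the coefficients of $\Phi_g$ are polynomials in $A$. There are absolute constants $\eta_0,C>0$ with the following properties. For $A>0$ and complex $q_1,q_2$ with $\eta\le\eta_0$, all the series $\Phi_g$ converge, and $|\Phi_0|\le C\eta$. For $q_1,q_2\ge0$, uniformly in $\eta\le\eta_0$,
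\begin{equation}\label{boxexp}
\log\cZ_L=\sum_{g=0}^JN^{2-2g}\Phi_g(q_1,q_2)+O(N^{-2J}).
\end{equation}
\end{prop}

The next section contains the proof.

\section{Proof of Proposition \ref{propZ}}

The identity behind the proof is the Nekrasov equation \cite{Nek}, which was introduced into the study of discrete ensembles in \cite{BGG1}. We view it as a linear equation for expectations and iterate it. For matrix models with a small potential, such an iteration is due to Guionnet and Maurel-Segala \cite{GM}.

Let $\hbar=1/N$ and $q_1,q_2\ge0$. In this section $\E$ and $\mathbb P$ refer to the probability measure $W/\cZ_L$, and all constants are absolute.

\subsection{Adding a box}
Put
\[
Y_\la(z)=z\prod_{\square\in\la}\left(1-\frac{\hbar^2}{(z-\hbar c)^2}\right),\qquad
p(\la,\square)=\frac{H(\la)}{H(\la+\square)} .
\]
We use the formulae of Kerov \cite{Ker},
\begin{equation}\label{kerov}
\frac1{Y_\la(z)}=\sum_{\square\text{ addable}}\frac{p(\la,\square)}{z-\hbar c}\,,\qquad
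Y_\la(z)=z-\hbar^2\sum_{\square\text{ removable}}\frac{p(\la-\square,\square)^{-1}}{z-\hbar c}\,.
\end{equation}
Define $b_j=b_j(\la)$ and $M_k=M_k(\la)$ by
\begin{equation}\label{bM}
\frac{Y_\la(z)}z=1-\sum_{j\ge2}b_jz^{-j},\qquad\frac z{Y_\la(z)}=\sum_{k\ge0}M_kz^{-k},
\end{equation}
and write $b_j'=b_j(\mu)$. Then $b_2=\hbar^2|\la|$, and by \eqref{kerov},
\begin{equation}\label{bj}
b_j=\hbar^2\sum_{\text{removable}}\frac{(\hbar c)^{j-2}}{p(\la-\square,\square)}\,,\qquad
M_k=\sum_{\text{addable}}p(\la,\square)(\hbar c)^k .
\end{equation}
In particular, for large $N$,
\begin{equation}\label{bbound}
|b_j(\la)|\le(2\de)^j\quad\text{if $\la$ has at most $L+1$ rows and columns.}
\end{equation}
From \eqref{dim} and \eqref{W} we obtain
\begin{equation}\label{ratio}
\frac{W(\la+\square,\mu)}{W(\la,\mu)}=\frac{p(\la,\square)^2}{\hbar^2}\,\Gamma(\hbar c),\qquad
\Gamma(z)=q_1e^{-Az}\,Y_\mu(-1-z)^2 .
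\end{equation}

Let $\mathcal B$ be the event that $\la$ or $\mu$ has a row or a column of length $L$.

\begin{lem}\label{bdry}
$\mathbb P(\mathcal B)\le4(C_1\eta)^L$.
\end{lem}

\begin{proof}
By \eqref{ratio},
\[
W(\la,\mu)=W(\emptyset,\mu)\,\hbar^{-2|\la|}H(\la)^{-2}\prod_{\square\in\la}\Gamma(\hbar c).
\]
For real $|z|\le\de$ we have $0\le\Gamma(z)\le2q_1e^{A\de}$ and, if $q_1>0$, $|(\log\Gamma)'(z)|\le A+5$. Suppose that the first row of $\la$ has length $L$, and delete it to obtain $\la^*$. The hook lengths of that row have product at least $L!$. The other hook lengths do not change, and the contents of the other boxes, at most $L^2$ in number, change by $1$. Therefore
\[
\frac{W(\la,\mu)}{W(\la^*,\mu)}\le\frac{(2N^2q_1e^{A\de})^L}{(L!)^2}\,e^{(A+5)L^2/N}\le(C_1\eta)^L .
\]
The map $\la\mapsto\la^*$ is injective on the diagrams with $\la_1=L$. The first column of $\la$, and the diagram $\mu$, are treated in the same way.
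\end{proof}

\subsection{The operator $\cK$}
Regard $z$, $b_j$, $b_j'$ as independent variables. For a formal series $\Phi$ in them, let $\|\Phi\|_r$ be the number obtained by replacing each coefficient with its absolute value and setting
\[
z=r,\qquad b_j=b_j'=\frac{r^j}{12j^2} .
\]
This norm is submultiplicative, and it is multiplicative on monomials. By \eqref{bbound}, if $\Phi$ does not contain $z$, then
\begin{equation}\label{eval}
|\Phi(\la,\mu)|\le\|\Phi\|_{1/8}
\end{equation}
for all diagrams with at most $L+1$ rows and columns.

By \eqref{bM}, $M_k$ is a polynomial in the $b_j$, and
\[
\Gamma=q_1e^{-Az}\Big(1+z-\sum_{j\ge2}(-1)^jb_j'(1+z)^{1-j}\Big)^2 .
\]
Adding to $\la$ a box with $\hbar c=z$ multiplies $Y_\la(\zeta)$ by $1-\hbar^2/(\zeta-z)^2$. This corresponds to the substitution
\[
T:\ b_j\mapsto b_j+\hbar^2\Big[(j-1)z^{j-2}-\sum_{i=2}^{j-2}(j-1-i)z^{j-2-i}b_i\Big],\qquad b_j'\mapsto b_j' .
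\]
Let $I_j$ be the linear map which sends $z^i\Phi$ to $M_{j-2+i}\Phi$ for every $\Phi$ not containing $z$.

We now define a linear operator $\cK$ on series in the $b_j,b_j'$. Set $\cK1=0$. In every other monomial, mark one factor by any fixed rule. If the marked factor is $b_j$, put
\begin{equation}\label{K}
\cK(b_j\Phi)=I_j(\Gamma\cdot T\Phi).
\end{equation}
If it is $b_j'$, use the same formula with the roles of $(\la,q_1)$ and $(\mu,q_2)$ exchanged. The operator $\cK$ is linear in $(q_1,q_2)$, and it depends on $\hbar$ only through $\hbar^2$. It makes sense for complex $q_1,q_2,\hbar$.

\begin{lem}\label{norm}
Let $C_2=6144$ and $\sg=24|\hbar|^{2/3}$. For complex $q_1,q_2,\hbar$ and $\frac18\le r\le\frac14$,
\[
\|\cK\Phi\|_r\le C_2\eta\,\|\Phi\|_{re^\sg}.
\]
Consequently,
\begin{equation}\label{Kd}
\|\cK^d\Phi\|_{1/8}\le(C_2\eta)^d\|\Phi\|_{1/4}\qquad\text{if}\quad|\hbar|\le(48d)^{-3/2}.
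\end{equation}
\end{lem}

\begin{proof}
The sum of $i^{-2}(k-i)^{-2}$ over $2\le i\le k-2$ is at most $6k^{-2}$. Expanding $(1-\sum b_jz^{-j})^{-1}$ in a geometric series, we get for $k\ge2$
\[
\|M_k\|_r\le\frac{r^k}{k^2}\sum_{n\ge1}\frac{6^{n-1}}{12^n}=\frac{r^k}{6k^2}.
\]
Also $M_0=1$ and $M_1=0$. If $k\ge\max(2,j-2)$, then $k\ge j/2$. Hence the norm of $I_j$ is at most $4r^{j-2}/j^2=48r^{-2}\|b_j\|_r$.

Next, $\|\Gamma\|_r\le2\eta$. Finally,
\[
\|Tb_j-b_j\|_r\le2j|\hbar|^2r^{j-2}\le\left(12j|\hbar|^{2/3}\right)^3\|b_j\|_r .
\]
Since $1+a^3\le e^{2a}$ for $a\ge0$, this gives $\|Tb_j\|_r\le\|b_j\|_{re^\sg}$. Therefore $\|T\Phi\|_r\le\|\Phi\|_{re^\sg}$.

Inserting the three bounds into \eqref{K} proves the first claim for monomials, and thus for all $\Phi$. The second claim follows by iteration, because $d\sg\le\frac12$ and $e^{1/2}<2$.
\end{proof}

\begin{lem}\label{loop}
Let $\Phi(0)$ denote the constant term of $\Phi$. If $\|\Phi\|_{e^\sg/8}<\infty$, then
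\[
\big|\E\Phi-\Phi(0)-\E\,\cK\Phi\big|\le C\eta\,\mathbb P(\mathcal B)\,\|\Phi\|_{1/8}.
\]
\end{lem}

\begin{proof}
It is enough to consider a monomial $b_j\Phi$ with the marked factor $b_j$. Insert the first formula of \eqref{bj}, take the smaller diagram as the summation variable, and use \eqref{ratio}. This gives
\[
\E[b_j\Phi]=\E\sum_\square p(\la,\square)(\hbar c)^{j-2}\,\Gamma(\hbar c)\,\Phi(\la+\square,\mu),
\]
where $\square$ runs over those addable boxes for which $\la+\square$ still has at most $L$ rows and columns.

By the second formula of \eqref{bj}, the same sum over all addable boxes is the value of $\cK(b_j\Phi)$ at $(\la,\mu)$. Boxes are omitted only on the event $\mathcal B$. Since $\sum p=1$, inequality \eqref{eval} bounds the omitted part by $(2\de)^{j-2}\,2\eta\|\Phi\|_{1/8}\le C\eta\|b_j\Phi\|_{1/8}$.
\end{proof}

\subsection{Iteration}
Choose $\eta_0$ so that $C_1\eta_0\le\frac12$ and $C_2\eta_0\le\frac12$. Put
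\[
\phi_d=\frac1d\left(\cK^d(b_2+b_2')\right)(0).
\]
This is a homogeneous polynomial of degree $d$ in $q_1,q_2$. By \eqref{Kd}, it is an even analytic function of $\hbar$ for $|\hbar|<(48d)^{-3/2}$, and there $|\phi_d|\le(C_2\eta)^d$. Write $\phi_d=\sum_g\phi_{d,g}\hbar^{2g}$. The Cauchy inequalities give
\begin{equation}\label{cauchy}
|\phi_{d,g}|\le(48d)^{3g}(C_2\eta)^d .
\end{equation}

Let $D=\lfloor\sqrt N\rfloor$. For large $N$ we have $\hbar\le\frac12(48D)^{-3/2}$, so Lemma \ref{loop} can be applied $D$ times, starting from $\Phi=b_2+b_2'$. With Lemma \ref{bdry} and \eqref{Kd}, we obtain
\[
\hbar^2\,\E\left(|\la|+|\mu|\right)=\sum_{d=1}^{D-1}d\,\phi_d+O\left((C_2\eta)^D+(C_1\eta)^L\right).
\]
The left side is the derivative of $\hbar^2\log\cZ_L(tq_1,tq_2)$ in $\log t$ at $t=1$. Replace $(q_1,q_2)$ by $(tq_1,tq_2)$ and integrate over $0<t\le1$ with respect to $dt/t$. The result is
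\begin{equation}\label{logZL}
\hbar^2\log\cZ_L=\sum_{d=1}^{D-1}\phi_d+O\left((C_2\eta)^D+(C_1\eta)^L\right).
\end{equation}

Fix $d$ and a large $N$, and let $\eta\to0$. The series $\cZ$ and $\cZ_L$ agree up to degree $L$. So \eqref{logZL} shows that $\phi_d$ is the part of degree $d$ of $\hbar^2\log\cZ$ when $\hbar=1/N$. That part is meromorphic at $\hbar=0$, and the two functions agree on a sequence tending to $0$. Hence they coincide near $0$.

This proves \eqref{formal} with $\Phi_g=\sum_d\phi_{d,g}$. The coefficients are polynomial in $A$, because this is true of the Laurent coefficients of each $W(\la,\mu)$. The convergence of $\Phi_g$ and the bound on $\Phi_0$ follow from \eqref{cauchy}.

Finally, for $d<D$, inequality \eqref{cauchy} gives
\[
\Big|\phi_d-\sum_{g\le J}\phi_{d,g}\hbar^{2g}\Big|\le2(48d)^{3J+3}\,2^{-d}\,\hbar^{2J+2}.
\]
We sum this over $d$ and use \eqref{logZL}. The terms $\phi_{d,g}$ with $d\ge D$ and $g\le J$ add up to less than any power of $1/N$. This proves \eqref{boxexp}. \qed

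\section{Large $N$ asymptotics of $Z_N$}\label{secZ}

\subsection{Large $A$}
Fix $A\ge A_0$, where $A_0$ is sufficiently large, and put
\[
f_g(\zeta)=\Phi_g\big(qe^{-A\zeta},qe^{A\zeta}\big),\qquad|q|\le2e^{-A/2},\quad|\zeta|\le2\de .
\]
In this domain $\eta\le2e^{-A/5}\le\eta_0$. So $f_g$ is analytic in $(q,\zeta)$, and $|f_0|\le2Ce^{-A/5}$. It is even in $\zeta$ by the symmetry between $\la$ and $\mu$. Let $B=f_0''(0)$. Increasing $A_0$ if necessary, we get from the Cauchy inequalities that
\begin{equation}\label{small}
|B|\le1,\qquad|f_0(\zeta)-f_0(0)|\le\tfrac12|\zeta|^2\quad\text{for }|\zeta|\le\de .
\end{equation}
Define even polynomials $Q_0=1,Q_1,Q_2,\dots$ by the formal identity
\begin{equation}\label{Q}
\exp\sum_{g\ge0}N^{2-2g}f_g(s/N)=e^{N^2f_0(0)+f_1(0)+Bs^2/2}\sum_{j\ge0}N^{-2j}Q_j(s).
\end{equation}
Their coefficients are analytic in $q$.

\emph{The formal series.} By \eqref{GT}, \eqref{formal} and \eqref{Q},
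\begin{equation}\label{strexp}
Z^{\rm str}=e^{N^2f_0(0)+f_1(0)}\sum_{j\ge0}N^{-2j}\int Q_j(s)e^{Bs^2/2}\nu(ds).
\end{equation}
By \eqref{small}, these integrals converge uniformly for $|q|\le2e^{-A/2}$, so they are analytic in $q$. The integral with $j=0$ does not vanish. Indeed, it is $\sum_nq^{n^2}e^{Bn^2/2}$ for $U(N)$ and $(1-B/A)^{-1/2}$ for $SU(N)$.

Taking the logarithm of \eqref{strexp}, we obtain \eqref{genus} with every $\cF_g(q,A)$ analytic in $|q|<2e^{-A/2}$. In particular, $\cF_g$ converges absolutely at $q=e^{-A/2}$.

\emph{The partition function.} Now let $q=e^{-A/2}$, and insert \eqref{boxexp} into \eqref{conf}. By \eqref{small}, the term with a given $s$ is $O\big(e^{N^2f_0(0)-(A-1)s^2/2}\big)$. Thus the terms with $|s|>\log N$ make a relative contribution smaller than any power of $1/N$. In the other terms we apply Taylor's formula to $f_g(s/N)$. Uniformly in $|\tau|\le\frac12$, this gives the asymptotic expansion
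\begin{equation}\label{trueexp}
Z_N(A,\tau)\sim e^{N^2f_0(0)+f_1(0)}\sum_{j\ge0}N^{-2j}\sum_{s\in\tau+\Z}Q_j(s)e^{-(A-B)s^2/2}.
\end{equation}
The sum with $j=0$ is a theta function of $\tau$. It is the counterpart of the factor $\vartheta_4(n\omega)$ in \cite{BL}.

For $\tau=0$, the right side of \eqref{trueexp} is \eqref{strexp} for $U(N)$. After the integration \eqref{SU}, it is \eqref{strexp} for $SU(N)$. This proves \eqref{mainf} for each $A\ge A_0$.

\subsection{All $A>\pi^2$}
Integrate \eqref{expA} from $A_0$ to $A$, and use \eqref{trueexp} at $A_0$. We obtain
\[
\log Z_N(A,\tau)\sim\sum_{j\ge0}N^{2-j}G_j(A,\tau),
\]
where the $G_j$ are real analytic on $(\pi^2,\infty)\times\R$. The expansion is uniform for $|\tau|\le\frac12$ and for $A$ in compact sets.

For $A\ge A_0$, comparison with \eqref{trueexp} shows that $G_j=0$ for odd $j$ and that $G_0$ does not depend on $\tau$. By analyticity, both facts hold for all $A>\pi^2$. Hence $\log Z_N^U$ has an expansion in even powers of $1/N$ with real analytic coefficients. By \eqref{SU},
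\[
\log Z_N^{SU}(A)\sim N^2G_0(A)+\log\left[\sqrt{\frac A{2\pi}}\int_{-1/2}^{1/2}
\exp\Big(\sum_{g\ge1}N^{2-2g}G_{2g}(A,\tau)\Big)d\tau\right],
\]
so the same is true of $\log Z_N^{SU}$.

The coefficients of an asymptotic expansion are unique. Therefore, for $A\ge A_0$, the coefficients just found are equal to $\cF_g(e^{-A/2},A)$, and they provide the analytic continuations $F_g$. Finally, $F_0'=a_0=\frac1{24}-\frac{m_2}2$ by Proposition \ref{propRH}. This completes the proof of Theorem \ref{main}. \qed

\appendix

\section{Proof of formula (\ref{dim})}\label{appA}

By the hook-content formula, the first factor in \eqref{dim} is the product of the dimensions of $[\la,\emptyset]$ and $[\emptyset,\mu]$. Divide the product \eqref{weyl} for $[\la,\mu]$ by the two products for these signatures. Everything cancels, except for the pairs of indices $(i,N+1-j)$ in which $i$ is a row of $\la$ and $j$ is a row of $\mu$. With $n=N+1-i-j$, such a pair contributes
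\[
\frac{n\,(n+\la_i+\mu_j)}{(n+\la_i)(n+\mu_j)}
=\prod_{c=1-i}^{\la_i-i}\ \prod_{c'=1-j}^{\mu_j-j}\frac{(N+c+c'-1)(N+c+c'+1)}{(N+c+c')^2}\,,
\]
because the product on the right telescopes in $c$ and then in $c'$. Taking the product over $i$ and $j$ gives \eqref{dim}.

\end{document}
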